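\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{problem}[lemma]{Problem}

\newcommand{\Aff}{{\mathbb A}}
\newcommand{\Ad}{{\mathbf A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\et}{et}
\numberwithin{equation}{section}

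\title[Rational points and universally trivial Chow groups]{Insufficiency of the \'etale-Brauer obstruction for universally $\CH_0$-trivial varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G12; Secondary 11G35, 14C25, 11U05}

\begin{document}

\begin{abstract}
Over every number field we construct a smooth projective variety that is universally $\CH_0$-trivial, has non-empty \'etale-Brauer set, and has no rational point. More generally, the set of rational points of any projective variety is the image of the set of rational points of a variety with the first two properties. These results are unconditional. Using the $abc$ inequality, we show that the examples can also be made simply connected. The construction combines a quadratic and a cubic norm equation with genus one fibrations that admit isogenies of coprime degrees to rational varieties.
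\end{abstract}

\maketitle

\section{Introduction}

This paper concerns varieties that resemble rational varieties as far as zero-cycles are concerned. A smooth projective variety $Y$ over a field $k$ is \textsf{universally $\CH_0$-trivial} if
\[
\deg\colon \CH_0(Y_F)\longrightarrow \Z
\]
is an isomorphism for every field extension $F/k$. Rational varieties have this property. It implies that every unramified invariant of $Y$ with values in a cycle module is constant \cite{Mer}. Over a number field, such a variety has a zero-cycle of degree $1$ and no non-zero holomorphic forms of positive degree. It satisfies $\Br Y_F=\Br F$ for all $F$, and geometrically it has no non-trivial abelian \'etale covers. If it is also rationally connected, a conjecture of Colliot-Th\'el\`ene predicts that it satisfies the Hasse principle. We show that without rational connectedness its rational points are as hard to control as those of an arbitrary variety.

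Poonen \cite{Poo10} gave the first failure of the Hasse principle that is not explained by the \'etale-Brauer obstruction. V\'arilly-Alvarado and Viray \cite[Theorem~1.3]{VAV} extended his construction by means of Ch\^atelet $p$-folds, and examples of dimension two followed \cite{HS,CPS}. All of these varieties map onto curves of positive genus. This raised the question of how simple the geometry of an example can be. Smeets \cite{Sme} found examples with trivial Albanese variety and, assuming the $abc$ conjecture, a simply connected one. To our knowledge, no universally $\CH_0$-trivial variety over a number field was known to violate the Hasse principle at all.

\begin{thm}\label{thm:main}
Let $k$ be a number field, let $X$ be a product of projective spaces over $k$ of positive dimension, and let $V\subsetneq X$ be a closed subset. There is a smooth, projective, geometrically integral $k$-variety $Y$ of dimension $\dim X+6$, with a morphism $Y\to X$, such that
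\begin{enumerate}
\item $Y$ is universally $\CH_0$-trivial;
\item the \'etale-Brauer set $Y(\Ad_k)^{\et,\Br}$ is non-empty;
\item the image of $Y(k)$ in $X(k)$ is $V(k)$.
\end{enumerate}
\end{thm}

Taking $X=\PP^1$ and $V=\emptyset$ gives the following.

\begin{cor}\label{cor:HP}
Over every number field there is a universally $\CH_0$-trivial $7$-fold with non-empty \'etale-Brauer set and no rational point.
\end{cor}

The geometric fundamental group of these examples has no non-trivial abelian quotient, but it is not trivial. To remove it we use the $abc$ inequality, which is stated in \S\ref{subsec:threefold}.

\begin{thm}\label{thm:sc}
Assume the $abc$ inequality for $k$. Then Theorem~\ref{thm:main} holds with a variety $Y$ of dimension $\dim X+7$ that is, in addition, geometrically simply connected.
\end{thm}

A proof of the $abc$ inequality over number fields has just been announced by OpenAI \cite{OAIabc}; see also \cite{BB2}. We keep the inequality as a hypothesis so that its role is visible. It is not used in Theorem~\ref{thm:main}.

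\subsection{Applications to diophantine sets}

Hilbert's tenth problem over $\Q$ was recently answered in the negative \cite{OAIH10}. Bhargava and Burungale \cite{BB1,BB2} went on to show that $\Z$ is diophantine in every number field $k$. Hence the diophantine subsets of $k^m$ are exactly the recursively enumerable ones. (For general $k$ they rely on \cite{OAIabc}.) Their result gives the following consequence of our theorems.

\begin{cor}\label{cor:dioph}
Let $k$ be a number field. Consider the class of smooth, projective, geometrically integral $k$-varieties that are universally $\CH_0$-trivial and have non-empty \'etale-Brauer set.
\begin{enumerate}
\item Every recursively enumerable subset of $k^m$ is the image of $Y(k)$ under a morphism $Y\to\PP^m$, for some $Y$ in this class.
\item No algorithm decides, for $Y$ in this class, whether $Y(k)$ is empty.
\end{enumerate}
If the $abc$ inequality holds for $k$, the same is true of the subclass of geometrically simply connected varieties.
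\end{cor}

\subsection{Method and sources}

The overall strategy is Poonen's \cite{Poo09,Poo10}. One starts from a base whose rational points lie in finitely many fibers of a map to $\PP^1$, and places insoluble norm equations above them. The difficulty is to do both steps without creating any non-trivial class of zero-cycles, over any field. In each step we combine pieces of coprime degrees. Each piece is rational, so the combination is invisible to zero-cycles, but the combination still restricts rational points.

In \S\ref{sec:models} the pieces are two norm equations, which take the place of the Ch\^atelet $p$-folds of \cite{VAV}. In \S\ref{sec:bases} they are genus one fibrations. The criterion we apply to these, Lemma~\ref{lem:isogeny}, is an integral variant of the argument of Bloch, Kas and Lieberman \cite{BKL}. For a criterion for complex surfaces, see \cite{ACTP}. Our use of multiple fibers with Faltings' theorem follows Darmon and Granville \cite{DG}. Their use with $abc$ on simply connected varieties is due to Campana \cite{Cam} and Smeets \cite{Sme}. Related threefolds, fibered in Enriques or K3 surfaces, appear in \cite{BCJW}.

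We do not solve the two problems on Ch\^atelet $p$-folds posed in \cite[\S6]{VAV}.

\subsection{Notation}

All fields have characteristic $0$, and $k$ is a number field. A variety is \textsf{nice} if it is smooth, projective and geometrically integral. We write $A_0(Y)$ for the degree zero part of $\CH_0(Y)$, and we put
\[
W=\PP^1\setminus\{0,\infty,1,-1\},
\]
with coordinate $x$. Finite places are identified with their normalized valuations.

The set $Y(\Ad_k)^{\et,\Br}$ consists of the adelic points with the following property. For every torsor $Y'\to Y$ under a finite $k$-group, the point lifts to a point of the Brauer--Manin set of some twist of $Y'$.

We use some standard facts about nice varieties without comment. The groups $\CH_0$, $\Br$ and $\pi_1$ are stable birational invariants. A zero-cycle can be moved, within its class, into any dense open set. The $k_v$-points of a dense open set are dense in $Y(k_v)$.

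\section{Smooth proper models of a pair of norm equations}\label{sec:models}

Fix cyclic extensions $K_2/k$ and $K_3/k$ of degrees $2$ and $3$. By the Chebotarev density theorem there is a finite place $w$ of $k$ that is inert in both. Fix $\varpi\in k$ with $w(\varpi)=1$.

Let $B$ be a nice $k$-variety and let $u\in k(B)^\times$. Let $B^\circ$ be the largest open set on which $u$ is regular and invertible. Define $Y^\circ\subseteq B^\circ\times W\times\Aff^2\times\Aff^3$ by
\begin{equation}\label{eq:norms}
\N_{K_2/k}(\vec y)=u\,x,\qquad \N_{K_3/k}(\vec z)=u\,\frac{x-1}{x+1}.
\end{equation}
This is a torsor over $B^\circ\times W$ under a torus of dimension $3$. It is therefore smooth and geometrically integral, of dimension $\dim B+4$. Let $Y_{B,u}$ be a nice compactification of $Y^\circ$ on which the projection to $B$ is a morphism.

\begin{lemma}\label{lem:split}
After base change to either $K_2$ or $K_3$, the variety $Y_{B,u}$ is birational over $B$ to $B\times\PP^4$.
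\end{lemma}

\begin{proof}
Over $K_2$, a linear change of variables turns the first norm form into $y_1y_2$. The second equation determines $x$ from $\vec z$, and the first then determines $y_2$ from $y_1$. Over $K_3$ the second norm form becomes $z_1z_2z_3$. The first equation determines $x$ from $\vec y$, and the second determines $z_3$ from $z_1$ and $z_2$.
\end{proof}

The following observation will be used twice.

\begin{lemma}\label{lem:val}
Let $(F,v)$ be a discretely valued field, let $g\in F^\times$ satisfy $v(g)\equiv1\pmod 6$, and let $x\in W(F)$. Then either $v(gx)$ is odd, or $v\bigl(g\,\frac{x-1}{x+1}\bigr)$ is prime to $3$.
\end{lemma}

\begin{proof}
If $v(gx)$ is even, then $v(x)$ is odd and hence non-zero. In that case $(x-1)/(x+1)$ is a unit.
\end{proof}

\begin{prop}\label{prop:points}
Let $Y=Y_{B,u}$.
\begin{enumerate}
\item Let $b\in B(k_w)$. If $u$ is regular at $b$ and $w(u(b))=1$, then no point of $Y(k_w)$ lies above $b$.
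\item Let $F/k$ be a field extension and let $\beta\in B^\circ\bigl(F((\eps))\bigr)$ specialize to $b\in B(F)$. If $u(\beta)$ is a square in $F((\eps))$, then some point of $Y(F)$ lies above $b$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Near a point of $Y(k_w)$ above $b$ there would be a point of $Y^\circ(k_w)$ with $w(u)=1$. Since $w$ is inert in $K_j$, non-zero norms from $K_j\otimes k_w$ have valuation divisible by $j$. So \eqref{eq:norms} contradicts Lemma~\ref{lem:val}.

(2) Write $u$ for $u(\beta)$. For $M$ large, the element
\[
x=\frac{u+\eps^{3M}}{u-\eps^{3M}}
\]
lies in $1+\eps F[[\eps]]$, and so it is a square. Thus $ux=c^2$ for some $c$, while $u(x-1)/(x+1)=\eps^{3M}$. The scalars $c\in K_2\otimes F((\eps))$ and $\eps^M\in K_3\otimes F((\eps))$ solve \eqref{eq:norms}. Since $Y$ is proper, the resulting point specializes to an $F$-point above $b$.
\end{proof}

\section{The Chow group and the \'etale-Brauer set}\label{sec:chow}

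\subsection{Isogenies of coprime degrees}

\begin{lemma}\label{lem:isogeny}
Let $S$ be a nice $k$-variety. Suppose that a dense open set $S^\circ\subseteq S$ has a smooth proper morphism to a variety $U$ whose geometric fibers are connected curves of genus one. Suppose also that there are finite \'etale $U$-morphisms
\[
\rho_j\colon S^\circ\to S_j^\circ\qquad(1\le j\le r)
\]
of degrees $d_j$, where each $S_j^\circ$ is a $k$-rational variety and $\gcd(d_1,\dots,d_r)=1$. Then $S$ is universally $\CH_0$-trivial.
\end{lemma}

\begin{proof}
Choose nice compactifications $S_j$ of the $S_j^\circ$. After blowing up $S$ outside $S^\circ$, we may assume that each $\rho_j$ extends to a morphism $S\to S_j$. We have $\rho_j^{-1}(S_j^\circ)=S^\circ$, because $S^\circ\to S_j^\circ$ is proper.

Let $F/k$ be a field extension. Fix $j$, and write $\rho=\rho_j$ and $d=d_j$. Since $S$ and $S_j$ are smooth of the same dimension, there is a pull-back map
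\[
\rho^*\colon\CH_0(S_{j,F})\to\CH_0(S_F).
\]
It sends a closed point of $S^\circ_{j,F}$ to its inverse image.

A closed point $P$ of $S^\circ_F$ lies on the fiber $\Gamma$ above some closed point of $U_F$. Geometrically, the restriction of $\rho$ to $\Gamma$ is the quotient by a group $G$ of $d$ translations. For a geometric point $R$ of $\Gamma$, the divisor $\sum_{g\in G}[R+g]-d[R]$ has class $\sum_{g\in G}g$ in the Jacobian. This class is killed by $d$. The Picard group of $\Gamma$ injects into its geometric Picard group, so $d\,\rho^*\rho_*P$ and $d^2P$ are linearly equivalent on $\Gamma$. Such points $P$ generate $\CH_0(S_F)$, and therefore
\[
d\,\rho^*\rho_*=d^2\qquad\text{on }\CH_0(S_F).
\]
Now $A_0(S_{j,F})=0$, since $S_j$ is rational. Hence $d_j^2$ kills $A_0(S_F)$ for every $j$, and $A_0(S_F)=0$.

Finally, the inverse image of a $k$-point of $S_j^\circ$ is a zero-cycle of degree $d_j$. So the degree map is surjective.
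\end{proof}

\subsection{Extensions of coprime degrees}

\begin{prop}\label{prop:transfer}
Let $Y\to S$ be a morphism of nice $k$-varieties. Suppose that, after base change to each of $K_2$ and $K_3$, the variety $Y$ is birational over $S$ to $S\times\PP^N$.
\begin{enumerate}
\item If $S$ is universally $\CH_0$-trivial, then so is $Y$.
\item The morphism $Y\to S$ induces an isomorphism of geometric fundamental groups.
\item Let $P_0\in S(k)$. An adelic point of $Y$ all of whose components lie above $P_0$ belongs to $Y(\Ad_k)^{\et,\Br}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Given $F/k$, let $F_j$ be a compositum of $F$ and $K_j$. Then $[F_j:F]$ divides $j$, and $\deg\colon\CH_0(Y_{F_j})\to\Z$ is an isomorphism. By pull-back and push-forward, $j$ kills both the kernel and the cokernel of $\deg\colon\CH_0(Y_F)\to\Z$. This holds for $j=2$ and $j=3$, so both groups vanish.

(2) This is the stable birational invariance of $\pi_1$.

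(3) By (2) and the homotopy exact sequence, $\pi_1(Y)\to\pi_1(S)$ is an isomorphism. So a torsor over $Y$ under a finite $k$-group is the pull-back of a torsor over $S$. Twist the latter so that $P_0$ lifts to a $k$-point $P_0'$, and let $S'$ be the connected component containing $P_0'$. Then $S'$ and $Y'=Y\times_SS'$ are nice. Our adelic point lifts to an adelic point $(y'_v)$ of $Y'$ all of whose components lie above $P_0'$.

Let $\mathcal A\in\Br Y'$. Over $K_j$, the variety $Y'$ is birational over $S'$ to $S'\times\PP^N$. Hence the restriction of $\mathcal A$ to $Y'_{K_j}$ comes from $\Br S'_{K_j}$. Taking corestrictions shows that $j\mathcal A$ comes from $\Br S'$. Thus $\mathcal A=3\mathcal A-2\mathcal A$ is the pull-back of some $\mathcal B\in\Br S'$, and
\[
\sum_v\operatorname{inv}_v\mathcal A(y'_v)=\sum_v\operatorname{inv}_v\mathcal B(P'_0)=0
\]
by global reciprocity.
\end{proof}

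\section{A surface and a threefold with few rational points}\label{sec:bases}

\subsection{The surface}

\begin{prop}\label{prop:surface}
There is a nice surface $S$ over $\Q$, with a non-constant morphism $t\colon S\to\PP^1$, such that
\begin{enumerate}
\item $S$ is universally $\CH_0$-trivial and $S(\Q)\ne\emptyset$;
\item $t(S(k))$ is finite for every number field $k$.
\end{enumerate}
\end{prop}

We recall the required part of the theory of Kodaira, Ogg and Shafarevich; see \cite[Chapter~V]{CD}. Let $J$ be the generic fiber of a relatively minimal rational elliptic surface with section over $\PP^1_{\Qbar}$. Write $\Qbar(t)_b$ for the completion at $b$. Then localization is an isomorphism
\begin{equation}\label{eq:OS}
\HH^1(\Qbar(t),J)\xrightarrow{\ \sim\ }\bigoplus_{b\in\PP^1(\Qbar)}\HH^1(\Qbar(t)_b,J).
\end{equation}
If the fiber $J_b$ is smooth, reduction identifies the summand at $b$ with the group of continuous homomorphisms $\widehat\Z(1)\to J_b(\Qbar)$. The relatively minimal model of a $J$-torsor has $q=0$ and $\chi(\OO)=1$. The multiplicity of its fiber at $b$ is the order of the local class at $b$. Apart from this multiplicity, that fiber has the same Kodaira type as $J_b$.

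\begin{proof}[Proof of Proposition~\ref{prop:surface}]
\textbf{Step 1: the Jacobian.} There are elliptic curves over $\Q$ with a rational point of order $7$, having infinitely many $j$-invariants. Their quotients by these points contain $\mu_7$. Choose such a quotient with $j\neq0$, and write it as $\eta^2=\xi^3+A\xi+b_7$ with $A\ne0$. Consider the curve
\[
J\colon\ \eta^2=\xi^3+A\xi+t
\]
over $\Q(t)$. It defines a rational elliptic surface with a fiber of type $\mathrm{II}^*$ at $t=\infty$. The Shioda--Tate formula shows that $J(\Qbar(t))$ is finite. It therefore injects into the component group of this additive fiber, so $J(\Qbar(t))=0$.

If $b_2=-(c^3+Ac)$ with $c\in\Q$, then $J_{b_2}$ contains the point $(c,0)$. Next let $\xi_0=-\lambda^2$ with $\lambda\in\Q^\times$, and define $b_3$ by
\[
3\xi_0^4+6A\xi_0^2+12b_3\xi_0-A^2=0.
\]
The left side is the third division polynomial of $J_{b_3}$ evaluated at $\xi_0$, and
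\[
\xi_0^3+A\xi_0+b_3=-3\left(\frac{3\xi_0^2+A}{6\lambda}\right)^2.
\]
For general $c$ and $\lambda$ we thus obtain distinct $b_2,b_3,b_7\in\Q$ such that each $J_{b_m}$ is smooth and contains $\mu_m$ over $\Q$.

\textbf{Step 2: the torsors.} For $m\in\{2,3,7\}$, the composite $\widehat\Z(1)\to\mu_m\to J_{b_m}(\Qbar)$ is a Galois-invariant element of order $m$ in the right side of \eqref{eq:OS}. Since $J(\Qbar(t))=0$, the Hochschild--Serre spectral sequence gives
\[
\HH^1(\Q(t),J)=\HH^1(\Qbar(t),J)^{\Gal(\Qbar/\Q)}.
\]
We obtain a class $\alpha_m\in\HH^1(\Q(t),J)$ of order $m$.

For any class $\alpha$, let $S(\alpha)\to\PP^1_\Q$ be the relatively minimal model of the corresponding torsor. Its fiber at infinity has type $\mathrm{II}^*$. The dual graph of this fiber has no non-trivial automorphism, so all nine components are defined over $\Q$. The intersection point of two adjacent components is a rational point of $S(\alpha)$. We put
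\[
S=S(\alpha_2+\alpha_3+\alpha_7).
\]

\textbf{Step 3: $S(n\alpha_m)$ is $\Q$-rational when $\gcd(n,m)=1$.} This surface has exactly one multiple fiber, say $mF_0$. By the canonical bundle formula its canonical class is $-F_0$. It is therefore geometrically rational by Castelnuovo's criterion, and its geometric Picard group is free of rank $10$. The nine components at infinity and an ample class defined over $\Q$ span a subgroup of finite index. So Galois acts trivially on the geometric Picard group.

It follows that every $(-1)$-curve is defined over $\Q$, and this remains true after contracting one. By successive contractions we reach a form of $\PP^2$ or of a Hirzebruch surface. It has a rational point and trivial Galois action on its Picard group, so it is $\Q$-rational.

\textbf{Step 4: zero-cycles.} Let $\alpha=\alpha_2+\alpha_3+\alpha_7$ and $n=42/m$. Then $n\alpha=n\alpha_m$, and $\gcd(n,m)=1$. Multiplication by $n$ on $J$ induces a finite \'etale map of degree $n^2$ from the torsor with class $\alpha$ to the torsor with class $n\alpha$. These maps extend over a dense open subset of $\PP^1$. Their degrees $21^2$, $14^2$ and $6^2$ have no common factor. By Step~3 and Lemma~\ref{lem:isogeny}, $S$ is universally $\CH_0$-trivial. This proves (1).

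\textbf{Step 5: rational points.} Let $D$ be the Klein quartic. Over $\Qbar$ it is a Galois cover of $\PP^1$ branched exactly at $b_2,b_3,b_7$, with ramification indices $2,3,7$. The fibers of $S$ at these points have multiplicities $2,3,7$. By Abhyankar's lemma and purity of the branch locus, the normalization $S'$ of $S\times_{\PP^1}D$ is \'etale over $S$.

We may enlarge $k$ so that all this is defined over $k$. By the Chevalley--Weil theorem, there is a finite extension $k'/k$ such that every point of $S(k)$ lifts to $S'(k')$. Then $t(S(k))$ is contained in the image of $D(k')$, which is finite by Faltings' theorem.
\end{proof}

\subsection{The threefold}\label{subsec:threefold}

Let $h$ be the logarithmic height relative to $k$, and let $q_v$ be the cardinality of the residue field at a finite place $v$.

\medskip
\noindent\textbf{The $abc$ inequality for $k$.} For every $\delta>0$ there is a constant $C$ such that, for all $a\in k\setminus\{0,1\}$,
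\begin{equation}\label{eq:abc}
h(a)\le(1+\delta)\sum_{\substack{v\text{ finite}\\ v(a)\neq0\text{ or }v(a-1)>0}}\log q_v+C.
\end{equation}
We need only the case $\delta=1/10$.

\begin{prop}\label{prop:threefold}
There is a nice threefold $T$ over $\Q$, with a non-constant morphism $t\colon T\to\PP^1$, such that
\begin{enumerate}
\item $T$ is universally $\CH_0$-trivial and $T(\Q)\neq\emptyset$;
\item $T(\C)$ is simply connected;
\item $t(T(k))$ is finite for every number field $k$ that satisfies the $abc$ inequality.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: construction.} We start from the pencil of plane cubics
\[
(X_0+X_1)(X_1+X_2)(X_2+X_0)=tX_0X_1X_2.
\]
This is the universal elliptic curve with a point of order $6$; see \cite{Bea}. It defines an elliptic scheme $\calE$ over
\[
U=\Spec\Q[t,\Delta^{-1}],\qquad \Delta=t(t+1)(t-8),
\]
with origin $O$ and a section $R$ of exact order $6$. The surface $\calE$ is $\Q$-rational, being birational to $\PP^2$. Since $\Pic U=0$, there is a function $f$ on $\calE$ with divisor $6R-6O$. Put
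\[
\tau=t^5-1,\qquad g=\tau f.
\]
The polynomials $\tau$ and $\Delta$ are coprime. Let $U'\subseteq U$ be the complement of the zeros of $\tau$, and let $\calE'$ be its inverse image in $\calE$. Choose $Q_0\in\calE'(\Q)$ outside $O\cup R$, and scale $f$ so that $g(Q_0)=1$.

Let $T^\circ$ be the normalization of $\calE'\times W$ in the extension given by
\begin{equation}\label{eq:threefold}
y^2=g\,x,\qquad z^3=g\,\frac{x-1}{x+1}.
\end{equation}
The divisors of both right sides are divisible by $6$, so $T^\circ\to\calE'\times W$ is finite \'etale. Over a geometric point of $U'\times W$, it is the cover of an elliptic curve obtained by adjoining $f^{1/6}$. This cover is connected of degree $6$, because $R$ has exact order $6$. Thus $T^\circ\to U'\times W$ is smooth and proper, with connected geometric fibers of genus one. Let $T$ be a nice compactification of $T^\circ$ on which $t$ and $x$ are morphisms to $\PP^1$.

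\textbf{Step 2: proof of (1).} Let $T_2^\circ$ and $T_3^\circ$ be the intermediate covers obtained by adjoining only $y$ and only $z$, respectively. Each equation in \eqref{eq:threefold} can be solved for $x$. So these covers have function fields $\Q(\calE)(y)$ and $\Q(\calE)(z)$, and they are $\Q$-rational. The maps from $T^\circ$ to them have degrees $3$ and $2$. By Lemma~\ref{lem:isogeny}, $T$ is universally $\CH_0$-trivial.

Above $Q_0$ there is a $\Q((\eps))$-point of $T^\circ$, given by
\[
z=\eps,\qquad x=\frac{1+\eps^3}{1-\eps^3},\qquad y=\sqrt{x}.
\]
It specializes to a point of $T(\Q)$.

\textbf{Step 3: proof of (2).} Let $\Pi=\pi_1(T(\C))$. By (1), the unramified cohomology group $\HH^1(T(\C),\Z/n\Z)$ vanishes for every $n$. As $\Pi$ is finitely generated, it is perfect.

Let $\Pi_t$ be the image in $\Pi$ of the fundamental group of a general fiber of $t$. Remove finitely many fibers so that $t$ becomes a topological fibration. One recovers $\Pi$ from the fundamental group of what remains by killing a meridian of each removed component. A meridian of a component of multiplicity $e$ maps to the $e$-th power of a small loop in the base. Hence $\Pi_t$ is normal and
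\[
\Pi/\Pi_t\cong\langle\gamma_1,\dots,\gamma_r\mid \gamma_1^{m_1}=\dots=\gamma_r^{m_r}=\gamma_1\cdots\gamma_r=1\rangle,
\]
where $m_i$ is the greatest common divisor of the multiplicities in the $i$-th removed fiber.

The closure of the inverse image of $O\times\{2\}$ in $T^\circ$ has intersection number $6$ with the fibers of $t$. So every $m_i$ divides $6$. Since $\Pi/\Pi_t$ is perfect, the $m_i$ are pairwise coprime, and therefore at most two of them exceed $1$. The group $\Pi/\Pi_t$ is then cyclic and perfect, which gives $\Pi_t=\Pi$.

The same argument applies to the map $x$, using the inverse image of $\{Q_0\}\times W$. Thus the subgroup $\Pi_x$ coming from a general fiber of $x$ also equals $\Pi$.

Now consider the exact sequence
\[
\Z^2\longrightarrow\pi_1(T^\circ(\C))\longrightarrow\pi_1(U'(\C))\times\pi_1(W(\C))\longrightarrow1.
\]
The middle group surjects onto $\Pi$. Let $\Lambda\subseteq\Pi$ be the image of $\Z^2$. Loops in a general fiber of $t$ or of $x$ can be moved into $T^\circ$ within that fiber. The two kinds of loops map to different factors of the product on the right. Therefore
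\[
\Pi=[\Pi,\Pi]=[\Pi_t,\Pi_x]\subseteq\Lambda.
\]
So $\Pi$ is both abelian and perfect, and it is trivial.

\textbf{Step 4: proof of (3).} Choose a positive integer $M$ divisible by the resultant of $\tau$ and $\Delta$. We take $M$ such that $\calE$ extends to an elliptic scheme over $\Z[M^{-1},t,\Delta^{-1}]$ on which the divisor of $f$ is still $6R-6O$.

Let $v\nmid M$ be a finite place of $k$. We claim that no point of $T(k_v)$ satisfies $v(\tau)=1$. If one did, there would be such a point in $T^\circ(k_v)$ whose image $Q\in\calE(k_v)$ lies outside $O\cup R$. At this point $t$ is integral and $\Delta$ is a unit. By properness, $Q$ extends to an integral point of the elliptic scheme. Locally on that scheme $f$ is a unit times a sixth power, so $6$ divides $v(f(Q))$. Hence $v(g(Q))\equiv1\pmod6$, and \eqref{eq:threefold} contradicts Lemma~\ref{lem:val}. This proves the claim.

Let $t_0\in k^\times$ lie in $t(T(k))$, with $t_0^5\ne1$. By the claim, each $v\nmid M$ with $v(t_0^5-1)>0$ has $v(t_0^5-1)\ge2$. Therefore
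\[
\sum_{v(t_0^5-1)>0}\log q_v\le\tfrac52h(t_0)+O(1),\qquad\text{while}\qquad\sum_{v(t_0)\ne0}\log q_v\le2h(t_0).
\]
Applying \eqref{eq:abc} to $a=t_0^5$ with $\delta=1/10$ gives
\[
5h(t_0)\le\tfrac{99}{20}h(t_0)+O(1).
\]
So $h(t_0)$ is bounded, and Northcott's theorem completes the proof.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:sc}}

\subsection{Prescribing the rational points}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:sc}]
For Theorem~\ref{thm:main}, let $Z$ be the base change to $k$ of the surface in Proposition~\ref{prop:surface}. For Theorem~\ref{thm:sc}, use the threefold in Proposition~\ref{prop:threefold} instead. In both cases $Z$ is universally $\CH_0$-trivial, it has a $k$-point $P_0$, and $t(Z(k))$ is finite. Composing $t$ with a suitable map $\PP^1\to\PP^1$, we obtain a non-constant morphism
\[
s\colon Z\to\PP^1\qquad\text{with}\qquad s(Z(k))=\{0\}.
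\]

\textbf{Step 1: an auxiliary finite scheme.} Choose $a,b\in k^\times$ such that none of $a$, $b$ and $ab$ is a square. At all but finitely many places, one of these three is a local square. Choose a non-square $c\in k^\times$ that is a square at each remaining place. The scheme
\[
(\theta^2-a)(\theta^2-b)(\theta^2-ab)(\theta^2-c)=0
\]
consists of closed points of degree $2$, and it has a $k_v$-point for every place $v$. Embed it in a copy of $\PP^1$ in $X$, and call its image $\Theta$.

\textbf{Step 2: a function cutting out $V(k)$.} Embed $X$ in $\PP^n$, with coordinates $X_0,\dots,X_n$. Choose forms $f_1,\dots,f_r$ of a common degree $d$ whose zero set in $X$ is $V\cup\Theta$. Let $L/k$ be an extension of odd degree at least $\max(r,n+1)$. Its norm form $\N_{L/k}$ has no non-trivial zero over $k$ or over any quadratic extension of $k$. Put
\[
\varphi=\frac{\N_{L/k}(f_1,\dots,f_r,0,\dots,0)}{\N_{L/k}(X_0^d,\dots,X_n^d,0,\dots,0)}\in k(X).
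\]
This function is regular at every closed point of degree at most $2$. It vanishes on $\Theta$, and its zeros in $X(k)$ are exactly the points of $V(k)$. Since $X(k)$ is Zariski dense, $\varphi\neq0$.

\textbf{Step 3: the variety $Y$.} With $\varpi$ as in \S\ref{sec:models}, set
\[
B=Z\times X,\qquad u=\varpi+\left(\frac{s}{\varphi}\right)^2,\qquad Y=Y_{B,u}.
\]
Then $\dim Y=\dim X+\dim Z+4$, as required. The variety $X$ is rational. So by Lemma~\ref{lem:split}, the morphism $Y\to Z$ satisfies the hypothesis of Proposition~\ref{prop:transfer}. Hence $Y$ is universally $\CH_0$-trivial. In the case of Theorem~\ref{thm:sc}, it is also geometrically simply connected.

\textbf{Step 4: rational points map into $V$.} Suppose that a point of $Y(k)$ lies above $(P,\xi)\in Z(k)\times X(k)$, with $\xi\notin V(k)$. Then $s(P)=0$ and $\varphi(\xi)\in k^\times$. So $u$ is regular at $(P,\xi)$, with value $\varpi$. This contradicts Proposition~\ref{prop:points}(1).

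\textbf{Step 5: zeros of $\varphi$ lift.} Let $F/k$ be any field extension, and let $\xi\in X(F)$ be a point at which $\varphi$ is regular and vanishes. We claim that $Y$ has an $F$-point above $(P_0,\xi)$.

The varieties $Z$ and $X$ are smooth and geometrically integral. So there are $F[[\eps]]$-points $P(\eps)$ and $\xi(\eps)$, reducing to $P_0$ and $\xi$, on which $s$ and $\varphi$ are non-zero power series. The series $\varphi(\xi(\eps))$ has positive order. After replacing $\xi(\eps)$ by $\xi(\eps^N)$ for large $N$, the quotient $s/\varphi$ has a pole along $\beta=(P(\eps),\xi(\eps))$. Along $\beta$ the function
\[
u=(s/\varphi)^2\bigl(1+\varpi(\varphi/s)^2\bigr)
\]
is then a non-zero square in $F((\eps))$. Proposition~\ref{prop:points}(2) proves the claim.

Taking $F=k$ shows that every point of $V(k)$ lifts to $Y(k)$. With Step~4, this proves (3). Taking $F=k_v$ and $\xi\in\Theta(k_v)$ gives, for every place $v$, a point of $Y(k_v)$ above $P_0$. By Proposition~\ref{prop:transfer}(3), these points form an element of $Y(\Ad_k)^{\et,\Br}$. This proves (2).
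\end{proof}

\subsection{Diophantine sets}

We use the following theorem of Poonen \cite[Theorem~1.3]{Poo09}. If $U$ is an open subvariety of a projective $k$-variety $\overline U$, then there are a projective $k$-variety $V$ and a morphism $V\to\overline U$ under which the image of $V(k)$ is $U(k)$.

\begin{proof}[Proof of Corollary~\ref{cor:dioph}]
(1) Let $A\subseteq k^m$ be recursively enumerable. By \cite{BB2}, it is the projection of $U(k)$ for some closed subvariety $U\subseteq\Aff^m\times\Aff^r$. Apply Poonen's theorem to the closure of $U$ in $\PP^m\times\PP^r$. This gives a projective variety $V$ and a morphism $V\to\PP^m$ under which the image of $V(k)$ is $A$. Its graph embeds $V$ as a proper closed subset of some $X=\PP^m\times\PP^N$. Now apply Theorem~\ref{thm:main}.

(2) Take $m=1$, and let $A\subseteq\Z$ be recursively enumerable but not recursive. For $a\in\Z$, let $V_a\subseteq X$ be the fiber of $V$ above $a$. Fix once and for all the finite data $V$, $Z$, $s$, $\Theta$, $K_2$, $K_3$ and $\varpi$. The passage from $V_a$ to the variety $Y_a$ of Theorem~\ref{thm:main} is then effective, since resolution of singularities in characteristic $0$ is algorithmic \cite{BM}. We have $Y_a(k)\ne\emptyset$ if and only if $a\in A$. So no algorithm decides whether $Y_a(k)$ is empty.

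For the last assertion, use Theorem~\ref{thm:sc} in place of Theorem~\ref{thm:main}.
\end{proof}

\section{Open Problems}

Our examples are not rationally connected. The bases in \S\ref{sec:bases} depend on fibers without reduced components, and such fibers cannot occur in a rationally connected fibration over a curve. The results are therefore consistent with Colliot-Th\'el\`ene's conjecture, and in particular with the behavior expected of Ch\^atelet $p$-folds.

A universally $\CH_0$-trivial curve is a projective line. Corollary~\ref{cor:HP} leaves the dimensions from $2$ to $6$ open.

\begin{problem}
Is there a universally $\CH_0$-trivial surface over a number field that violates the Hasse principle?
\end{problem}

The rational points of the varieties in Theorem~\ref{thm:main} remain non-dense over every number field.

\begin{problem}
Let $Y$ be a geometrically simply connected, universally $\CH_0$-trivial variety over a number field. Suppose that its rational points become Zariski dense over some finite extension. Must $Y$ satisfy the Hasse principle?
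\end{problem}

\end{document}
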